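# Two sharp thresholds for the hard-core model on linear hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $k$-uniform linear hypergraphs of maximum degree $\Delta$, with $k\ge3$ fixed and $\Delta\to\infty$. We prove that the zeros of their independence polynomials first accumulate on the positive axis at $\Delta\lambda^{k-1}\sim \mathrm e/(k-1)$. We also prove that approximate counting becomes hard only at $\Delta\lambda^{k-1}\sim\mathrm e$. For graphs the two thresholds coincide. Finally, we give an FPRAS for the number of independent sets when $\Delta\le(1-o_k(1))2^{k-1}$, which is optimal up to a constant factor unless NP = RP.

## 1. Introduction

A hypergraph is *linear* if any two edges share at most one vertex. Let $\mathcal H(k,\Delta)$ be the class of finite $k$-uniform linear hypergraphs of maximum degree at most $\Delta$. For $H=(V,E)$ with $n=|V|$, let $\mathcal I$ be the family of vertex sets containing no edge, and put
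$$Z_H(\lambda)=\sum_{I\in\mathcal I}\lambda^{|I|},\qquad \mu(I)=\frac{\lambda^{|I|}}{Z_H(\lambda)},\qquad p=\frac{\lambda}{1+\lambda}.$$
Let $P_v$ be conditional expectation under $\mu$ given all vertices other than $v$. Put $Q_v=\mathrm{Id}-P_v$ and $Q=\sum_vQ_v$. The Glauber dynamics has transition operator $\mathrm{Id}-Q/n$. Let $\gamma(H,\lambda)$ be the least nonzero eigenvalue of $Q$.

For graphs, a single threshold $\lambda_c(\Delta)\sim \mathrm e/\Delta$ governs both zeros [PR] and complexity [W, S, SS].

### Previous results

**Zeros.** Galvin, McKinley, Perkins, Sarantis and Tetali [G+] proved that $Z_H(z)\ne0$ for $|z|\le\Delta^\Delta/(\Delta+1)^{\Delta+1}$. For linear hypergraphs they conjectured a zero-free disk with radius of order $\Delta^{-1/(k-1)}$. Zhang [Z] disproved this using negative zeros of size $O(\log\Delta/\Delta)$.

That leaves open the question along the positive axis, which is the one relevant to phase transitions. There, Bencs and Buys [BB] reached $\lambda_c(\Delta)$, and Liu, Wang, Yin and Yu [LWYY] reached order $\Delta^{-2/k}$. Neither result assumes linearity.

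**Algorithms.** For linear hypergraphs at $\lambda=1$, Hermon, Sly and Zhang [HSZ] proved rapid mixing for $\Delta$ up to order $2^k/k^2$. Qiu and Wang [QW] proved hardness for $\Delta\ge5\cdot2^{k-1}+1$ and asked where the transition lies. The optimal general counting local lemma [L+] reaches only $\Delta\approx 2^{k/2}$.

**Uniqueness and free energy.** Helmuth, Perkins and Sarantis [HPS] obtained uniqueness bounds by percolation. They conjectured that hypertrees give the optimal uniqueness thresholds, and that efficient algorithms exist up to those thresholds. First-order asymptotics of $\log Z_H$ at the scale $\Delta^{-1/(k-1)}$ were found in [J2, J3, KP].

### New results

Throughout, $r=k-1$. For fixed $k\ge 3$ and $c>0$, put
$$\lambda_*=(c/\Delta)^{1/r}.$$
In Theorems 1 and 2, $\Delta$ is sufficiently large in terms of $k$ and $c$.

**Theorem 1 (threshold for zeros).**

(a) If $c<\mathrm e/(k-1)$, there is an open set $U\subset\mathbb C$ containing $[0,\lambda_*]$ on which $Z_H\neq0$ for every $H\in\mathcal H(k,\Delta)$.

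(b) If $c>\mathrm e/(k-1)$, there is no such set, even for the hypertrees in $\mathcal H(k,\Delta)$.

**Theorem 2 (computational threshold).**

(a) If $c<\mathrm e$, then for all $H\in\mathcal H(k,\Delta)$ and $0<\lambda\le\lambda_*$,
$$\gamma(H,\lambda)\ge1-\sqrt{c/\mathrm e}-o(1).$$
In particular, there is an FPRAS for $Z_H(\lambda)$.

(b) If $c>\mathrm e$ and $\lambda\ge\lambda_*$, there is no FPRAS for $Z_H(\lambda)$ on $\mathcal H(k,\Delta)$ unless NP = RP.

**Theorem 3 (all parameters).** For all $k\ge2$, $\Delta\ge1$, $\lambda>0$ and $H\in\mathcal H(k,\Delta)$,
$$\gamma(H,\lambda)\ge1-\frac{\Delta p^{k-1}}{1-\vartheta},\qquad \vartheta=\min\Big\{p,\frac{2\lambda}{k-1}\Big\}.$$
In particular, the number of independent sets has an FPRAS when $\Delta<\big(1-\frac2{k-1}\big)2^{k-1}$.

Here and below, $o(1)$ refers to $\Delta\to\infty$ and is uniform in $H$ and in $0<\lambda\le\lambda_*$. In algorithmic statements $\lambda$ is a fixed rational.

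A gap gives an FPRAS in the standard way. Started from $\emptyset$, the dynamics is $\varepsilon$-close to $\mu$ after $O(\gamma^{-1}n\log(Z_H/\varepsilon))$ steps. The class is closed under deleting a vertex together with its edges, and $Z_{H-v}/Z_H=\mu(v\notin I)\ge1-p$ can be estimated by sampling.

Theorem 1 establishes the scale conjectured in [G+] along the positive axis, with the sharp constant. By interpolation [BB, §1.2], it also gives a deterministic FPTAS in that range. Theorem 2 shows that counting remains tractable beyond the point where zeros reach the axis. Theorem 3 reduces the gap in [QW] from $\Theta(k^2)$ to $5+o_k(1)$.

As an example, the triangles of $K_N$ form a member of $\mathcal H(3,N-2)$. So Glauber dynamics efficiently samples $G(N,C/\sqrt N)$ conditioned to be triangle-free, for every $C<\sqrt{\mathrm e}$. This was shown for small $C$ in [J1].

The constants in Theorems 1 and 2 are sharp as $\Delta\to\infty$. I do not determine the thresholds at fixed $\Delta$, or the sharp constant at $\lambda=1$. The width of $U$ depends on $\Delta$.

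### Methods and credit

Fixing vertices to be occupied can turn a linear hypergraph into an arbitrary graph of degree $\Delta$, at an activity far above $\lambda_c(\Delta)$. So methods that need correlation decay under every such pinning do not apply.

Section 2 combines the complex Markov chains of [LWYY] with alternating bounds in the spirit of [HN]. The new step is an exponential tail for the amount of randomness that determines one vertex, valid up to the sharp constant.

Section 3 starts from the Bochner identity [BCDP], in the form given in [Gö+]. We keep its second-order term and use it to force a local Poisson law. This is related to the locally stationary distributions of [LM+].

The matching lower bounds in Section 4 use known techniques: normal families as in [PR], and the reduction of [QW]. Section 5 is a local-gap argument of Knabe's type [K].

The letters $a,b$ denote edges. We write $S+v$ and $S-v$ for adding and removing an element.

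## 2. Zero-freeness: proof of Theorem 1(a)

Fix $0<\lambda\le\lambda_*$. In this section $w=p^r$. Thus $w\Delta\le c$ and $p=O(\Delta^{-1/r})$. Put $\alpha=rc/\mathrm e<1$.

### 2.1 The mean-field map

For $h\in[0,\infty)^V$ write $h(S)=\sum_{u\in S}h_u$, and define
$$\Phi(h)_v=w\sum_{a\ni v}\mathrm e^{-h(a-v)}\in[0,c].$$
This is the belief propagation map of [J2, J3] in logarithmic coordinates. Its Jacobian is $-M(h)$, where $M(h)_{vu}=w\,\mathrm e^{-h(a-v)}$ if $u\neq v$ lie in a common edge $a$, and all other entries are zero.

We have $M(h)\mathbf 1=r\Phi(h)$. Hence, with $s_a=\Phi(h)(a-v)$,
$$\big(M(\Phi(h))\,M(h)\mathbf 1\big)_v=rw\sum_{a\ni v}s_a\mathrm e^{-s_a}\le\alpha .$$
So $\Phi^2$ is an $\alpha$-contraction in the supremum norm, and $\Phi$ has a unique fixed point $h^*\in[0,c]^V$. The matrix $M=M(h^*)$ satisfies
$$M\mathbf 1\le rc\,\mathbf 1,\qquad M^2\mathbf 1\le\alpha\mathbf 1. \tag{1}$$

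Choose $\eta>0$ with $(1+\eta)^{2r}\alpha<1$. Then choose an even $m\ge2$ with $\exp(c\alpha^{m/2})\le1+\eta/2$. Both depend only on $k$ and $c$. The iterates $h^{(j)}=\Phi^j(0)$ satisfy
$$\mathrm e^{-h^{(m)}_v}\le(1+\eta/2)\,\mathrm e^{-h^*_v}. \tag{2}$$

### 2.2 The scan and its live sites

Identify $V$ with $\mathbb Z/n\mathbb Z$. A *site* is an integer $x\le0$, regarded as a time at which the vertex $\bar x=x\bmod n$ is updated. For a set $S$ of sites, $\bar S$ denotes its image in $V$.

Each edge $a\ni\bar x$ gives a *block* of $x$, consisting of the $r$ sites $y\in(x-n,x)$ with $\bar y\in a-\bar x$. By linearity, distinct blocks of $x$ have disjoint images. Join every site to all sites in its blocks. This graph has maximum degree at most $d=2r\Delta$, and distances between sites refer to it.

Let $(\xi_x)$ be independent Bernoulli$(p)$ bits, and call $x$ *on* if $\xi_x=1$. The systematic-scan heat-bath dynamics is
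$$\sigma_x=\xi_x\prod_{T\text{ block of }x}\Big(1-\prod_{y\in T}\sigma_y\Big). \tag{3}$$
Put $\sigma^0=\xi$, and let $\sigma^{j+1}$ be the right side of (3) evaluated at $\sigma^j$. Call $x$ *live* if $\sigma^m_x=1$. This depends only on the bits within distance $m$ of $x$.

The right side of (3) is decreasing in $\sigma$, and $m$ is even. Therefore
$$\sigma_x\le\sigma_x^m\quad\text{whenever the 0/1 field }\sigma\text{ satisfies (3) within distance }m\text{ of }x. \tag{4}$$

**Lemma 4.** If $W$ is a set of at most $\log^3\Delta$ sites, then
$$\mathbb P(\text{all sites of }W\text{ are live})\le p^{|W|}\prod_{v\in\bar W}(1+\eta)\mathrm e^{-h^*_v}.$$

*Proof.* Condition on all sites of $W$ being on, which has probability $p^{|W|}$. For each $v\in\bar W$, call the earliest site of $W$ over $v$ a *root*. Reveal $\xi_{x-n}$ for every root $x$. These bits are independent Bernoulli$(p)$, since $x-n\notin W$. We test the roots with $\xi_{x-n}=0$, one after another.

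*The test.* We ask queries of the form "is this block entirely on?". Let $S$ consist of $W$, the sites $x-n$ found to be on, and all blocks answered positively so far. Let $\mathcal N$ consist of the blocks answered negatively and the singletons $\{x-n\}$ found to be off.

Let $\mathrm{cl}(S)$ be the union of $\bar S$ and all edges having at least two vertices in $\bar S$. A block $T$ is currently *fresh* if $\bar T\cap\mathrm{cl}(S)=\emptyset$.

A test grows a tree of depth $m$ from its root. To expand a node $y$ of depth less than $m$, consider its blocks in turn:

- If the block is contained in $S$, skip it. Otherwise query it.
- If the answer is positive and the block was fresh, its sites become a *group* of children of $y$.
- If the answer is positive and the block was not fresh, abort the test.

Also abort once the test has received more than $\log\Delta$ positive answers. If the test finishes, give value 1 to the nodes at depth $m$. Give any other node value 1 exactly when none of its groups has all values 1. Return the value of the root.

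Put $L=\log^5\Delta$. Throughout all tests, $|S|<L$ and $|\mathrm{cl}(S)|\le kL^2$. Each site lies in at most $L$ members of $\mathcal N$, because the blocks of one expanded site are disjoint.

*Claim 1. If the root is live, its test aborts or returns 1.*

Adding a fresh block puts just one new edge inside $\bar S$, namely the edge defining that block. Indeed, any other new edge would have one vertex in the image of the block and $r\ge2$ vertices in the old $\bar S$, contradicting freshness.

Let $y$ be a non-root node of a test that has not aborted, and let $y'$ be its parent. By freshness, $y$ is the only site of $S$ over $\bar y$. So the only edges through $\bar y$ inside $\bar S$ are those of the groups of $y$ already found, and the edge through $\bar y$ and $\bar y'$.

The block of $y$ for this last edge contains $y'-n$, which is not in $S$. Indeed, if $y'$ is the root then $y'-n$ is off, and otherwise $y'$ is the only site of $S$ over $\bar y'$.

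Thus no block of a non-root node is skipped. Since $\sigma^j\le\xi$ for all $j$, induction from the leaves shows that a non-root node $y$ at depth $i$ has value $\sigma_y^{m-i}$. Skipping blocks of the root can only increase its value. This proves Claim 1.

*Claim 2. Given the history, any query is positive with probability at most $p$. A fresh query is positive with probability between $(1-rLp)w$ and $w$.*

Given the history, the bits outside $S$ have the product law conditioned on a decreasing event. Harris's inequality gives both upper bounds.

Let $T$ be a fresh block of $y$ that is about to be queried, and let $a$ be its edge. We show that every $F\in\mathcal N$ meeting $T$ has a site outside $S\cup T$. By freshness, $F$ is not one of the singletons. So $F$ is a block of some $y'\in S$, with edge $b$, say.

Suppose $b=a$. Then $\bar y'\in a\cap\bar S=\{\bar y\}$. Since $F$ meets $T$, this forces $y'=y$ and $F=T$, although $T$ has not yet been queried from $y$. So $b\ne a$, and $|F\cap T|=1$. If $F\subseteq S\cup T$, then $b$ has $r\ge2$ vertices in $\bar S$ and meets $\bar T$, contradicting freshness.

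Choose one site outside $S\cup T$ from each such $F$. By Harris's inequality and a union bound, all the chosen sites are off with probability at least $1-rLp$. On that event the bits of $T$ are unconstrained. This proves Claim 2.

*Comparison with a branching process.* Consider an ideal tree in which a node of type $u$ has, for each edge $a\ni u$ independently with probability $w$, a group of children of types $a-u$.

In one expansion of the test, at most $kL^2$ blocks are not fresh. By Claim 2, we can couple the expansion block by block to an ideal one, with failure probability at most
$$\Delta w\cdot rLp+kL^2(p+w)=O(L^2p).$$
A test makes $O(\log\Delta)$ expansions. The ideal tree of depth $m$ has expected size $O(1)$, so it has more than $\log\Delta$ groups with probability $o(1)$. Hence, given any earlier history, with probability $1-o(1)$ the test finishes and agrees with the ideal tree.

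Let $q_v^{(j)}$ be the probability that an ideal tree of depth $j$ with root type $v$ returns 1. Then $q^{(0)}_v=1$ and
$$q_v^{(j+1)}=\prod_{a\ni v}\Big(1-w\prod_{u\in a-v}q_u^{(j)}\Big).$$
By induction, $q_v^{(m)}=\mathrm e^{-h_v^{(m)}}+O(w)$.

So each test aborts or returns 1 with conditional probability at most $\mathrm e^{-h_v^{(m)}}+o(1)$. Multiply these bounds and average over the bits $\xi_{x-n}$. By Claim 1, the probability in the lemma is at most
$$p^{|W|}\prod_{v\in\bar W}\big(\mathrm e^{-h_v^{(m)}}+o(1)+p\big).$$
Now use (2) and $h_v^*\le c$. ∎

### 2.3 Clusters have exponential tails

A *chain* of length $R$ from $x_0$ is a sequence $(T_1,x_1,\dots,T_R,x_R)$ in which $T_i$ is a block of $x_{i-1}$ and $x_i\in T_i$. Its *spine* is $\{x_0,\dots,x_R\}$. It is *open* if all sites of all the $T_i$ are live. It is *reduced* if $x_i\notin T_1\cup\dots\cup T_{i-1}$ for each $i$.

Let $C(x)$ consist of $x$ and the endpoints of all open chains from $x$. A shortest open chain to a given endpoint is reduced, and so are its segments.

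**Lemma 5.** There is $\theta=\theta(k,c,\Delta)>0$ such that $\mathbb E\,\mathrm e^{\theta|C(x)|}<\infty$ for all $H$, $\lambda\le\lambda_*$ and $x$.

*Proof.* Put $R=2\lceil\log^2\Delta\rceil$. We first show that, for some $\tau=\tau(k,c)<1$ and every $x_0$,
$$\sum_{\text{reduced chains of length }R\text{ from }x_0}\mathbb P(\text{the chain is open})\le\tau^{R/2}. \tag{5}$$
Apply Lemma 4 to $W=\bigcup_i T_i$. Charge each factor in its bound to the step at which the site or vertex first appears. There are two kinds of step.

- If $\bar T_i$ is disjoint from the earlier $\bar T_j$, the step contributes $(1+\eta)^rM_{\bar x_{i-1}\bar x_i}$. Given $x_{i-1}$, the step is determined by $\bar x_i$.
- Given the earlier steps, there are at most $r^2R$ other choices of $(T_i,x_i)$. Each contributes at most $(1+\eta)^rp$, because $x_i$ is a new site.

Put $\beta=r^2Rp=o(1)$. By (1), the sum over two consecutive steps, given the earlier ones, is at most
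$$(1+\eta)^{2r}(\alpha+2rc\beta+\beta^2).$$
This is bounded away from 1 for large $\Delta$, which proves (5).

Put $\ell=2m+2$. Whether a chain is open depends only on the bits within distance $m+1$ of its spine. So chains whose spines are pairwise more than $\ell$ apart are open independently.

Start with $Y=\{x\}$, and repeat the following while some $y\in C(x)$ is at distance more than $\ell+R$ from $Y$. Take a shortest open chain from $x$ to $y$, and find its last spine site within distance $\ell$ of $Y$. The next site starts a reduced open chain of length $R$. That chain begins at distance exactly $\ell+1$ from $Y$, and its spine stays at distance more than $\ell$. Add this spine to $Y$.

If fewer than $j$ rounds are completed, then $|C(x)|\le j(R+1)d^{\ell+R+1}$.

If $j$ rounds are completed, the $j$ chains form a tree rooted at $\{x\}$, in which each chain starts at distance $\ell+1$ from the spine of its parent. A parent offers at most $B=(R+1)d^{\ell+1}$ starting sites, and its children use different ones. The infinite $B$-ary tree has at most $(\mathrm eB)^j$ rooted subtrees with $j$ non-root nodes.

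For each shape, use independence and sum (5) from the leaves upwards. The probability of completing $j$ rounds is then at most $(\mathrm eB\tau^{R/2})^j$. This is at most $2^{-j}$ for large $\Delta$, since $B$ is polynomially bounded in $\Delta$ and $R\ge2\log^2\Delta$. The lemma follows. ∎

### 2.4 Complex activities

Put $\delta=\theta/d^{m+2}$. Let $U_\lambda$ be the set of $z\in\mathbb C\setminus\{0,-1\}$ for which $\zeta=z/(1+z)$ satisfies
$$|\zeta|<\mathrm e^\delta p,\qquad |1-\zeta|<\mathrm e^\delta(1-p).$$
This is an open neighbourhood of $\lambda$ that does not depend on $H$. Fix $z\in U_\lambda$. Let $\mathbb E_\zeta$ denote summation over finitely many bits, with weight $\zeta$ for on and $1-\zeta$ for off.

Run the scan (3) on the sites in $(-Nn,0]$ from an initial state $I\in\mathcal I$, and call the result $\sigma[I]$. An update with the complex bit weights preserves the weights $z^{|I|}$: it splits the total weight of two independent sets $J$ and $J+v$ in the ratio $1:z$. So for $x\in(-n,0]$,
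$$\sum_{I\in\mathcal I:\ \bar x\in I}z^{|I|}=\sum_{I\in\mathcal I}z^{|I|}\,\mathbb E_\zeta\,\sigma_x[I]. \tag{6}$$

Call the first $(m+1)n$ sites of the run *early*, and the others *late*. Consider the following decision tree. Read all early bits. Then explore $C(x)$ from $x$, reading all bits within distance $m+1$ of each late site found. At most $(m+1)n+d^{m+2}|C(x)|$ bits are read.

These bits and $I$ determine $\sigma_x[I]$. The early values are clearly determined. At a late site $y\in C(x)$, (4) shows that only entirely live blocks can affect (3), and these consist of earlier sites of $C(x)$. So induction on time applies. If $C(x)$ contains no early site, the same induction shows that $\sigma_x[I]$ does not depend on $I$.

A leaf at depth $t$ of the decision tree has complex weight of modulus at most $\mathrm e^{\delta t}$ times its probability. Therefore
$$|\mathbb E_\zeta\sigma_x[\emptyset]|\le K_x:=\mathrm e^{\delta(m+1)n}\,\mathbb E\,\mathrm e^{\theta|C(x)|},$$
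$$|\mathbb E_\zeta\sigma_x[I]-\mathbb E_\zeta\sigma_x[\emptyset]|\le \mathrm e^{\delta(m+1)n}\,\mathbb E\big[\mathrm e^{\theta|C(x)|};\ C(x)\text{ has an early site}\big].$$
By Lemma 5, the last expression tends to 0 as $N\to\infty$. Letting $N\to\infty$ in (6) and summing over $x\in(-n,0]$ gives
$$|zZ_H'(z)|\le\Big(\sum_xK_x\Big)|Z_H(z)|\qquad\text{for all }z\in U_\lambda .$$
A zero of $Z_H$ in $U_\lambda$ would be a pole of $zZ_H'/Z_H$, so there is none.

Take $U$ to be the union of the sets $U_\lambda$ for $0<\lambda\le\lambda_*$, together with the open zero-free disk of [G+]. This proves Theorem 1(a). ∎

**Remark (uniqueness).** Freeze the vertices at distance at least $s$ from $\bar x$ to any feasible values, and scan the others. For large $N$, the induction above shows that $\sigma_x$ does not depend on the frozen values unless $|C(x)|\ge s-m-1$. The tail bound proved in Lemma 5 is uniform in $H$, so the influence of the boundary on any fixed finite set decays exponentially in $s$.

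Thus for $c<\mathrm e/(k-1)$ and $\lambda\le\lambda_*$, the Gibbs measure is unique on every infinite $k$-uniform linear hypergraph of maximum degree $\Delta$. Together with §4.1 and Theorem 2, this confirms the conjectures of [HPS] for linear hypergraphs, asymptotically in $\Delta$.

## 3. The spectral gap: proof of Theorem 2(a)

In this section $w=\lambda^r$. Again $w\Delta\le c$, and $\lambda=o(1)$. Put $\rho=\sqrt{c/\mathrm e}<1$.

### 3.1 The Bochner identity

For $J\in\mathcal I$, let $A(J)=\{v\notin J:J+v\in\mathcal I\}$ be the set of addable vertices. Let $\Omega_v=\{J:v\in A(J)\}$, a family closed under taking subsets. The operator $\mathcal L=-(1+\lambda)Q$ is
$$\mathcal Lf(J)=\sum_{t\in J}\big(f(J-t)-f(J)\big)+\lambda\sum_{u\in A(J)}\big(f(J+u)-f(J)\big).$$
For $g:\Omega_v\to\mathbb R$, put
$$N(g)=\sum_{J\in\Omega_v}\lambda^{|J|}g(J)^2,\qquad D(g)=\sum_{J\in\Omega_v}\lambda^{|J|}\sum_{t\in J}\big(g(J)-g(J-t)\big)^2.$$

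Given $f:\mathcal I\to\mathbb R$, define $g_v(J)=f(J+v)-f(J)$ on $\Omega_v$. Put $N=\sum_vN(g_v)$ and $D=\sum_vD(g_v)$. We use the inner product $\langle f,\tilde f\rangle=\sum_I\lambda^{|I|-1}f(I)\tilde f(I)$. Summation by parts gives
$$\langle f,-\mathcal L\tilde f\rangle=\sum_v\sum_{J\in\Omega_v}\lambda^{|J|}g_v(J)\tilde g_v(J),$$
and in particular $\langle f,-\mathcal Lf\rangle=N$.

Let $\mathcal L_v$ be the birth–death generator on $\Omega_v$ with the same rates. Direct subtraction gives, for $J\in\Omega_v$,
$$\mathcal Lf(J+v)-\mathcal Lf(J)=\mathcal L_vg_v(J)-(1+\lambda)g_v(J)-\lambda\sum_{\substack{u\in A(J)-v\\ J+u+v\notin\mathcal I}}g_u(J).$$
Taking $\tilde f=\mathcal Lf$, we obtain
$$\langle\mathcal Lf,\mathcal Lf\rangle=D+(1+\lambda)N+X,\qquad X=\sum_I\lambda^{|I|+1}\sum_{\substack{u\ne v\in A(I)\\ I+u+v\notin\mathcal I}}g_u(I)g_v(I). \tag{7}$$
Sums over $u\ne v$ are over ordered pairs.

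For a term of $X$, there is a unique edge $a$ through $u$ and $v$. It satisfies $a-u-v\subseteq I$, and $a\subseteq A(J)$ for $J=I\setminus a$. Conversely, if $a\subseteq A(J)$, then by linearity $a$ is the only edge inside $J\cup a$.

So $X$ is a sum over tuples $(J,a,u,v)$ with $a\subseteq A(J)$ and $u\ne v\in a$. The weight of a tuple is $w\lambda^{|J|}$, and $I=J\cup(a-u-v)$. Replacing $I$ by $J$ in each summand gives
$$X'=w\sum_J\lambda^{|J|}\sum_{a\subseteq A(J)}\ \sum_{u\ne v\in a}g_u(J)g_v(J).$$

Summing over the same tuples, we have
$$\sum w\lambda^{|J|}g_u(J)^2\le rcN,\qquad \sum w\lambda^{|J|}\big(g_u(I)-g_u(J)\big)^2\le k^2\lambda D.$$
For the second bound, add the $k-2$ vertices $t\in a-u-v$ one at a time and use Cauchy–Schwarz. Each intermediate set $J'$ has $w\lambda^{|J|}\le\lambda\cdot\lambda^{|J'|}$, and the pair $(u,t)$ determines $a$. A further application of Cauchy–Schwarz gives
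$$|X-X'|\le o(1)(N+D). \tag{8}$$

### 3.2 An inequality on one edge

**Lemma 6.** Let $h_1,\dots,h_k>0$. Put $\theta_i=\rho/h_i$ if $h_i<\rho$, and $\theta_i=\rho^{-1}\sum_{j\ne i}h_j$ otherwise. Then for all $y\in\mathbb R^k$,
$$\sum_{i\ne j}y_iy_j\ge-\sum_i\theta_iy_i^2.$$

*Proof.* By scaling, assume $\rho=1$. With $Y=\sum_i y_i$, we must show that $Y^2+\sum_i(\theta_i-1)y_i^2\ge0$. This is clear if every $\theta_i\ge1$.

Otherwise, say $\theta_1<1$. Then $\theta_1=s:=\sum_{j>1}h_j<1$, so $\theta_j=1/h_j>1$ for all $j>1$. Cauchy–Schwarz applied to $y_1=Y-\sum_{j>1}y_j$ gives
$$y_1^2\le\Big(1+\sum_{j>1}\frac{h_j}{1-h_j}\Big)\Big(Y^2+\sum_{j>1}(\theta_j-1)y_j^2\Big).$$
The first factor is at most $1+s/(1-s)=1/(1-\theta_1)$, which proves the claim. ∎

For $J\in\mathcal I$ and $v\in a$, define
$$h_u(J)=w\,\#\{b\ni u: b-u\subseteq A(J)\},\qquad s_{a,v}(J)=\sum_{u\in a-v}h_u(J),$$
$$\Lambda_v(J)=w\sum_{a\ni v:\ a-v\subseteq A(J)}s_{a,v}(J),\qquad \phi_v(J)=\big(\Lambda_v(J)-c/\mathrm e\big)_+ .$$
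Then $h_u\le c$, $s_{a,v}\le rc$ and $\phi_v\le rc^2$.

Apply Lemma 6 to each edge $a\subseteq A(J)$, with the numbers $h_u(J)$ for $u\in a$, and sum with weight $w$. The total coefficient of $g_v(J)^2$ is at most $\rho$ if $h_v(J)<\rho$. Otherwise it equals $\Lambda_v(J)/\rho\le\rho+\phi_v(J)/\rho$. Hence
$$X'\ge-\rho N-\rho^{-1}\sum_v\sum_{J\in\Omega_v}\lambda^{|J|}g_v(J)^2\phi_v(J). \tag{9}$$

### 3.3 The local Poisson bound

The function $\phi_v$ need not vanish. The next lemma shows that $g$ cannot concentrate where $\phi_v$ is appreciable unless $D(g)$ is very large.

**Lemma 7.** Uniformly in $v$ and $g:\Omega_v\to\mathbb R$,
$$\sum_{J\in\Omega_v}\lambda^{|J|}g(J)^2\phi_v(J)\le o(1)\big(N(g)+D(g)\big).$$

*Proof.* Fix $v$ and write $\phi,\Lambda,s_a$ for $\phi_v,\Lambda_v,s_{a,v}$. Normalize so that $N(g)=1$. Let $\mathbb E$ refer to the probability measure $\lambda^{|J|}g(J)^2$ on $\Omega_v$.

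If $D(g)>K$, then $\mathbb E\phi\le rc^2D(g)/K$. So it suffices to prove, for each fixed $K$, that $\mathbb E\phi=o(1)$ uniformly when $D(g)\le K$. Implied constants below may depend on $K$.

*Step 1: sparsity.* Since $g(J)^2\le2(g(J)-g(J-t))^2+2g(J-t)^2$, every $S\subseteq V$ satisfies $\mathbb E|J\cap S|\le2K+2\lambda|S|$. Thus
$$w\,\mathbb E|J\cap S|=O(\lambda)\qquad\text{when }|S|=O(\Delta). \tag{10}$$

*Step 2: moves.* For $a\ni v$, let
$$\mathcal T_a=\{b-u:\ u\in a-v,\ b\ni u,\ b\ne a\}.$$
By linearity and $r\ge2$, this family has the following properties:

- Its members are disjoint from $a$, and each determines its pair $(u,b)$.
- Two members share at most one vertex.
- Each vertex lies in at most $r$ members, and $|\mathcal T_a|\le r\Delta$.

Let $\mathcal E_{a,j}$ be the event that $J\cap a=\emptyset$ and $J$ contains exactly $j$ members of $\mathcal T_a$. Then $\mathcal E_{a,0}$ is the event $a-v\subseteq A(J)$.

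A *move* is a triple $(J,a,T)$ with
$$J\in\Omega_v,\quad a\ni v,\quad J\cap a=\emptyset,\quad T\in\mathcal T_a,\quad T\subseteq A(J).$$
Give it mass $w^2\lambda^{|J|}g(J)^2$, and put $J'=J\cup T$. The total mass is $O(1)$. For given $(J,a)$ with $J\cap a=\emptyset$, the number of moves is $s_a(J)/w-O(1)$.

Let $\Gamma(t)$ be the set of vertices sharing an edge with $t$. Call a move *good* if:

1. $w|J\cap\Gamma(t)|\le\sqrt\lambda$ for all $t\in T$;
2. no edge through $v$ meets both $T$ and $J$;
3. no member of $\mathcal T_a$ meets both $T$ and $J$.

By (10) and Markov's inequality, the moves violating condition 1 have mass $O(\sqrt\lambda)$. Given $(J,a)$, at most $r^2|J\cap\Gamma(v)|$ sets $T$ violate condition 2, and at most $r^3|J\cap\bigcup\mathcal T_a|$ violate condition 3. By (10), these moves have mass $O(\lambda)$.

A good move has the following three properties.

(A) $J'\in\Omega_v$. Since $T+v\subseteq A(J)$, an edge inside $J'+v$ must contain two vertices of $T+v$. If it contains two vertices of $T$, it is $T+u$ with $u\in a-v$, but $u\notin J'+v$. Otherwise it contains $v$, exactly one vertex of $T$, and a vertex of $J$. This contradicts condition 2.

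(B) If $J\in\mathcal E_{a,j}$, then $J'\in\mathcal E_{a,j+1}$. A newly contained member other than $T$ would meet both $T$ and $J$, contradicting condition 3.

(C) The values of $s_a$ and $\phi$ at $J$ and $J'$ differ by $O(\sqrt\lambda)$. To see this, consider a vertex of $A(J)\setminus A(J')$ outside the edge containing $T$. It is blocked by an edge through some $t\in T$ and some $t'\in J$, and it is determined by $(t,t')$. So
$$w\,|A(J)\setminus A(J')|\le wk+w\sum_{t\in T}|J\cap\Gamma(t)|=O(\sqrt\lambda).$$
By linearity, removing one vertex from $A(J)$ changes each $h_u$ by at most $w$. It therefore changes $s_a$ and $\Lambda$ by $O(w)$.

*Step 3: good moves hardly change $g$.* We claim that
$$\sum_{\text{good moves}}w^2\lambda^{|J|}\big(g(J')-g(J)\big)^2=O(\sqrt\lambda). \tag{11}$$
Order $T=\{t_1,\dots,t_r\}$ and put $J_i=J\cup\{t_1,\dots,t_i\}$. By Cauchy–Schwarz, each summand is at most
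$$r\sum_{i=1}^r w\lambda^{r-i}\cdot\lambda^{|J_i|}\big(g(J_i)-g(J_i-t_i)\big)^2.$$
We bound the total coefficient of each term of $D(g)$.

For $i<r$, a pair $(J_i,t_i)$ arises from at most $r\Delta$ moves. Its coefficient is therefore $O(w\lambda\Delta)=O(\lambda)$.

For $i=r$, the pair $(J',t_r)$ together with $t_1\in J'\cap\Gamma(t_r)$ determines the move. Indeed, $t_1$ and $t_r$ determine the edge $b$, then $u$ is the only vertex of $b\setminus J'$, and $u,v$ determine $a$. By condition 1 there are at most $\sqrt\lambda/w+r$ choices of $t_1$. So the coefficient is $O(\sqrt\lambda)$.

Since $D(g)\le K$, this proves (11).

*Step 4: switching.* For a fixed Lipschitz function $\psi(s)\ge0$ on $[0,rc]$, put
$$G_j(\psi)=w\sum_{a\ni v}\mathbb E\big[\mathbf 1_{\mathcal E_{a,j}}\,\phi\,\psi(s_a)\big].$$
By Step 2,
$$G_j(s\psi)=\sum_{\text{good moves with }J\in\mathcal E_{a,j}}w^2\lambda^{|J|}\,g(J)^2\phi(J)\psi(s_a(J))+o(1).$$
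By (C), (11) and Cauchy–Schwarz, we may replace $J$ by $J'$ inside $g$, $\phi$ and $s_a$ at a cost of $o(1)$. Also $w^2\lambda^{|J|}=w\lambda^{|J'|}$. By (A) and (B), each resulting pair $(J',a)$ has $J'\in\Omega_v\cap\mathcal E_{a,j+1}$, and it arises from at most $j+1$ moves. Therefore
$$G_j(s\psi)\le(j+1)\,G_{j+1}(\psi)+o(1).$$
Iterating gives $G_0(s^j\psi/j!)\le G_j(\psi)+o(1)$ for every fixed $j$.

Take $\psi(s)=s\mathrm e^{-s}\le1/\mathrm e$. The series $s=\sum_j s^j\psi(s)/j!$ converges uniformly on $[0,rc]$, so it can be truncated with arbitrarily small uniform error. For each $a$, the events $\mathcal E_{a,j}$ are disjoint. Hence
$$\mathbb E[\phi\Lambda]=G_0(s)\le\sum_{j\ge0}G_j(\psi)+o(1)\le\frac c{\mathrm e}\,\mathbb E\phi+o(1).$$
Thus $\mathbb E\phi^2=\mathbb E[\phi\,(\Lambda-c/\mathrm e)]=o(1)$, and so $\mathbb E\phi=o(1)$. ∎

Combining (7), (8), (9) and Lemma 7 gives
$$\langle\mathcal Lf,\mathcal Lf\rangle\ge(1-\rho-o(1))N+(1-o(1))D\ge(1-\rho-o(1))\,\langle f,-\mathcal Lf\rangle .$$
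Applying this to eigenfunctions shows that every nonzero eigenvalue of $-\mathcal L=(1+\lambda)Q$ is at least $1-\rho-o(1)$. Since $\lambda=o(1)$, Theorem 2(a) follows. ∎

## 4. Sharpness

In this section $d=\Delta-1$.

### 4.1 Proof of Theorem 1(b)

Let $H_0$ be a single vertex. Let $H_{j+1}$ have a root lying in $d$ edges, whose other vertices are the roots of disjoint copies of $H_j$. Let $q_j(z)$ be the occupation probability of the root of $H_j$, viewed as a rational function of the activity.

Suppose that an open set $U\supset[0,\lambda_*]$ is zero-free for all hypertrees in $\mathcal H(k,\Delta)$. We may assume $U$ is connected. Each $q_j$ is then holomorphic on $U$.

Joining the roots of $k$ copies of $H_j$ by one edge gives a hypertree in the class, with partition function $Z_{H_j}^k(1-q_j^k)$. So $q_j$ omits the $k$-th roots of unity on $U$. By Montel's theorem and $q_j(0)=0$, the family $(q_j)$ is locally bounded.

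For $\lambda>0$, the ratios $x_j=q_j/(1-q_j)$ satisfy
$$x_0=\lambda,\qquad x_{j+1}=F(x_j),\qquad F(x)=\lambda\Big(1-\Big(\frac{x}{1+x}\Big)^r\Big)^d.$$
For small $\lambda$, $F$ is a contraction of $[0,\lambda]$, so $q_j(\lambda)$ converges. By Vitali's theorem, $q_j(\lambda_*)$ converges too.

At $\lambda=\lambda_*$, the map $F$ is strictly decreasing and has a unique fixed point $x<\lambda_*$. Put $y=rdx^r\le rc$. The fixed-point equation and differentiation give
$$y\mathrm e^y=rc+o(1),\qquad |F'(x)|=y+o(1).$$
Since $rc>\mathrm e$, the fixed point is repelling for large $\Delta$. An orbit can converge to it only by hitting it. That is impossible, because $F$ is injective and $x_0\ne x$. ∎

### 4.2 Proof of Theorem 2(b)

Following [QW], take a $\Delta$-regular graph $G$ and add $k-2$ new private vertices to each edge. The resulting hypergraph $H$ lies in $\mathcal H(k,\Delta)$. With $q=p^{k-2}$,
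$$Z_H(\lambda)=(1+\lambda)^{(k-2)|E(G)|}\sum_{S\subseteq V(G)}\lambda^{|S|}(1-q)^{|E(G[S])|}.$$
The sum is an antiferromagnetic two-spin partition function, with tree recursion
$$F(x)=\lambda\Big(1-\frac{qx}{1+x}\Big)^d.$$
Sly and Sun [SS] proved that such a sum has no FPRAS on $\Delta$-regular graphs in the non-uniqueness region, unless NP = RP. Non-uniqueness holds when $|F'(x)|>1$ at the positive fixed point $x$.

Write $x=\lambda\mathrm e^{-h}$. Using $t/(1-t)\ge-\log(1-t)$,
$$|F'(x)|=\frac{dqx}{(1+x)(1+(1-q)x)}\ge\frac h{1+x}.$$
Choose $\varepsilon\in(0,1)$ with $c\,\mathrm e^{-1-\varepsilon}(1+\mathrm e^2\varepsilon)^{-k}>1$.

Suppose first that $x>\varepsilon$. Then $\lambda>\varepsilon$, so $qx/(1+x)$ is bounded below in terms of $k$ and $\varepsilon$. Also $(1-q)x\le(k-2)(1-p)\lambda\le k-2$. Hence $|F'(x)|>1$ for large $\Delta$.

Now suppose that $x\le\varepsilon$ and $|F'(x)|\le1$. Then $h\le1+\varepsilon$, so $x\ge\lambda\mathrm e^{-1-\varepsilon}$ and $\lambda\le\mathrm e^2\varepsilon$. It follows that
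$$|F'(x)|\ge d\lambda^{r}\,\mathrm e^{-1-\varepsilon}(1+\mathrm e^2\varepsilon)^{-k}.$$
Since $d\lambda^r\ge c(1-1/\Delta)$, this exceeds 1 for large $\Delta$, a contradiction. ∎

## 5. Proof of Theorem 3

Put $\kappa=p^{k-1}/(1-\vartheta)$. We may assume $\kappa<1$.

**Lemma 8.** If $H$ is a single edge, then $\gamma(H,\lambda)\ge1-\kappa$.

*Proof.* Let $\pi$ be the Bernoulli$(p)$ product measure on $\{0,1\}^k$. Let $f$ be defined everywhere except at the all-ones point $\mathbf 1$. Extend it to $\mathbf 1$ so that the differences $y_v=f(\mathbf 1)-f(\mathbf 1-v)$ sum to zero.

Expand $f$ in the orthonormal basis $\prod_{v\in S}\frac{\sigma_v-p}{\sqrt{p(1-p)}}$, with coefficients $\hat f_S$. The heat-bath Dirichlet form on the full cube is $\sum_S|S|\hat f_S^2$. Transitions involving $\mathbf 1$ contribute $p^k(1-p)\|y\|^2$ to it.

We have $y_v=(1-p)^{-1}\sum_{S\ni v}\hat f_S\lambda^{-|S|/2}$. Writing $y(S)=\sum_{v\in S}y_v$ and using $\sum_v y_v=0$, we get
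$$\|y\|^2=\frac1{1-p}\sum_S\hat f_S\,\lambda^{-|S|/2}\,y(S),\qquad \sum_{|S|=j}y(S)^2=\binom{k-2}{j-1}\|y\|^2.$$
Put $\mathcal A=\sum_{S\ne\emptyset}(|S|-1+\kappa)\hat f_S^2$, and let $B\sim\mathrm{Bin}(k-2,1-p)$. By Cauchy–Schwarz,
$$p^k(1-p)\|y\|^2\le\mathcal A\sum_{j=1}^{k-1}\binom{k-2}{j-1}\frac{p^{k-j}(1-p)^{j-1}}{j-1+\kappa}=\mathcal A\;p\,\mathbb E\frac1{B+\kappa}.$$

For $B\ge1$ we have $\frac1{B+\kappa}\le\min\{1,\frac2{B+1}\}$. Also $\mathbb E\frac1{B+1}\le\frac1{(k-1)(1-p)}$. Hence
$$p\,\mathbb E\frac1{B+\kappa}\le\frac{p^{k-1}}\kappa+\vartheta=1.$$
So the transitions avoiding $\mathbf 1$ contribute at least
$$\sum_S|S|\hat f_S^2-\mathcal A=(1-\kappa)\operatorname{Var}_\pi f\ge(1-\kappa)\min_t\sum_{\sigma\ne\mathbf 1}\pi(\sigma)(f(\sigma)-t)^2.$$
Dividing by $1-p^k$ gives the required Poincaré inequality. ∎

Now let $H\in\mathcal H(k,\Delta)$, and put $Q_a=\sum_{v\in a}Q_v$. Fix the configuration outside an edge $a$. By linearity, this configuration determines which vertices of $a$ are blocked by other edges.

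If some vertex is blocked, the conditional law on $a$ is a product measure, so the nonzero eigenvalues of $Q_a$ on it are at least 1. If none is blocked, Lemma 8 applies. Hence $Q_a^2\succeq(1-\kappa)Q_a$ on $L^2(\mu)$.

If $u,v$ share no edge, the projections $Q_u$ and $Q_v$ commute, so $Q_uQ_v\succeq0$. Every other pair of distinct vertices lies in exactly one edge. Therefore
$$Q^2\succeq Q+\sum_a(Q_a^2-Q_a)\succeq Q-\kappa\sum_aQ_a\succeq(1-\kappa\Delta)\,Q.$$
This proves Theorem 3. ∎
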